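\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{step}{Step}
\newtheorem{nasi}[thm]{}
\numberwithin{equation}{section}

\begin{document}

\title[X-METHOD FOR FOLIATED VARIETIES]{The X-method for foliated varieties in positive characteristic}
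\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\FF$ be a $p$-closed foliation on a normal projective variety $X$ of any dimension in characteristic $p>0$. Under a uniform klt hypothesis, we prove the basepoint free theorem, finite generation and the existence of flips for $tK_{\FF}+(1-t)K_X$ when $0\le t\le 1-1/p$. For every larger rational $t<1$, the first two statements fail on a surface. The proofs use neither vanishing theorems of Kodaira type nor resolution of singularities.
\end{abstract}

\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

In characteristic zero, the X-method produces sections of adjoint divisors from the Kawamata--Viehweg vanishing theorem. Tanaka \cite{Tanaka1} found a weak vanishing theorem in characteristic $p$ which suffices for surfaces, and he showed that it is false for threefolds.

In characteristic $p$, the divisor $K_X$ is tied to the canonical divisors of $p$-closed foliations $\FF$, which describe the purely inseparable quotients of $X$ of height one. The basic theorems of the minimal model theory fail for $K_{\FF}$, already on surfaces \cite{Bernasconi}. Between $K_X$ and $K_\FF$ lie the divisors
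$$K_t:=tK_{\FF}+(1-t)K_X .$$
For which $t$, and in which dimensions, do the conclusions of the X-method hold for $K_t$? We show that they hold in every dimension, and that the exact range is $t\le 1-1/p$.

In the following statements the ground field is algebraically closed of characteristic $p>0$, the variety $X$ is normal and projective, and $\FF$ is a $p$-closed foliation of any rank. \emph{Uniformly klt} means klt with a positive log canonical threshold for every effective Cartier divisor (Definition~\ref{uklt}). This holds, for example, if $X$ is smooth, $\FF$ is log canonical and $B=0$.

\begin{thm}[Basepoint free theorem]\label{0bpf}
Let $t$ be a rational number with $0\le t\le 1-1/p$, and let $(X,\FF,B,t)$ be uniformly klt. Let $L$ be a nef $\Q$-Cartier $\Q$-divisor such that $L-(K_t+B)$ is nef and big. Then $L$ is semi-ample.
\end{thm}

We deduce this from a finite generation theorem.

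\begin{thm}[Finite generation]\label{0fg}
Let $t$ be a rational number with $0\le t\le 1-1/p$.
\begin{enumerate}
\item If $(X,\FF,B,t)$ is uniformly klt and $K_t+B$ is big, then
$\bigoplus_{m\ge0}H^0(X,\lfloor m(K_t+B)\rfloor)$
is finitely generated.
\item For $0\le i\le \rho$, let $(X,\FF,B_i,t)$ be uniformly klt, let $A_i$ be an ample $\Q$-divisor, and let $D_i\sim_\Q K_t+B_i+A_i$. Then
$$\bigoplus_{m_0,\dots,m_\rho\ge0}H^0\Big(X,\Big\lfloor \sum m_iD_i\Big\rfloor\Big)$$
is finitely generated.
\end{enumerate}
\end{thm}

\begin{cor}[Existence of flips]\label{0flip}
Let $t$ be a rational number with $0\le t\le 1-1/p$, and let $(X,\FF,B,t)$ be uniformly klt. Let $f:X\to Z$ be a birational morphism to a normal projective variety such that $-(K_t+B)$ is $f$-ample. Then the $\OO_Z$-algebra $\bigoplus_m f_*\OO_X(\lfloor m(K_t+B)\rfloor)$ is finitely generated. In particular, if $f$ is small, then its flip exists.
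\end{cor}

Ordinary pairs are the case $t=0$. The upper bound on $t$ cannot be improved.

\begin{thm}\label{0sharp}
Assume that the ground field is not $\overline{\mathbb F}_p$, and let $t$ be a rational number with $1-1/p<t<1$. Then there are a uniformly klt quadruple $(X,\FF,B,t)$ with $\dim X=2$ and a nef and big Cartier divisor $L$ such that $L-(K_t+B)$ is ample, $L$ is not semi-ample, and the section ring of $L$ is not finitely generated.
\end{thm}

Our replacement for vanishing comes from one identity. The Cartier operator $\mathcal C$ fixes every logarithmic form $\eta=d\log x_1\wedge\dots\wedge d\log x_n$, so
$$s\eta=\mathcal C^e(s^{p^e-1}\cdot s\eta).$$
If $s\eta$ has no poles, this turns any decomposition of the section $s$ into a decomposition of $s\eta$, with control on the orders of vanishing of the summands. The klt condition supplies enough logarithmic forms to iterate the process (Theorem~\ref{key}). The bound $t\le 1-1/p$ says exactly that $K_t$ is a non-negative combination of the canonical divisors of $X$ and $X/\FF$, and each of these varieties has its own Cartier operator.

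We do not address termination of flips. We also do not prove that klt implies uniformly klt. In Theorem~\ref{0bpf} one cannot ask that all large multiples of $L$ be free, even for $t=0$ \cite{Tanaka2}.

\begin{nasi}[Overview of contents]
Section~1 fixes notation and lists the results we quote. Section~2 restates the klt condition in terms of logarithmic forms. Section~3 proves the substitute for the vanishing theorem. Section~4 applies it twice, first to construct a Zariski decomposition and then to prove that the positive part is semi-ample. Section~5 deduces Theorems~\ref{0bpf} and \ref{0fg} and Corollary~\ref{0flip}. Section~6 proves Theorem~\ref{0sharp}.
\end{nasi}

\begin{nasi}[Overview of related literature]
(Basepoint free theorem and flips)
In characteristic zero, finite generation is proved in \cite{BCHM}. In characteristic $p$, Keel \cite{Keel} proved a semi-ampleness criterion which we use in an essential way. The minimal model theory for threefolds with $p\ge5$ is developed in \cite{HX, CTX, Birkar, BW, HW}. See \cite{Waldron} for a recent cone theorem in dimension four. A proof of resolution of singularities in large characteristic is sketched in \cite{PS}, which also reports a formalized proof in all characteristics. We use neither.

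(Foliations)
In characteristic zero, the divisors $K_t$ are studied in \cite{SS} on surfaces and in \cite{CHL1, CHL2} for algebraically integrable foliations. Our klt condition is that of \cite{CHL1}. Theorem~\ref{0sharp} is in the spirit of Bernasconi's counter-examples for $K_\FF$ \cite{Bernasconi}.

(Methods)
Iteration with one fixed twist goes back to Siu \cite{Siu}. Theorem~\ref{key} can be viewed as an asymptotic relative of the summation formulas of Musta\c t\u a and Takagi \cite{Mustata, Takagi}, which Xu and Zhuang \cite{XZ} applied to pairs of valuations. Log discrepancies of real valuations are described by differential forms in \cite{Temkin} and by Frobenius in \cite{Canton}, and Section~2 is close to these papers. Differentiation of sections is borrowed from \cite{EKL}, the use of projective bundles from \cite{BCHM}, and the deduction of semi-ampleness from finite generation from \cite{CL}.
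\end{nasi}

\section{Notations}

The ground field $k$ is algebraically closed of characteristic $p>0$. The variety $X$ is normal and projective of dimension $n\ge1$, with function field $\KK$. For a $\Q$-divisor $Z$ we put
$$H^0(Z):=\{f\in\KK^*\mid \dv f+Z\ge0\}\cup\{0\}.$$
The product of two $k$-subspaces of $\KK$ is the span of the products of their elements.

A \emph{valuation} of $\KK$ is real-valued and trivial on $k$. It is \emph{divisorial} if it is a positive rational multiple of $\ord_E$ for a prime divisor $E$ over $X$. If $Z$ is $\Q$-Cartier, $v(Z)$ is computed from a local equation at the centre of $v$. For a finite-dimensional subspace $0\ne V\subset\KK$ put $v(V):=\min_{f\in V}v(f)$. A function of $v$ is \emph{elementary} if it is a $\Q$-linear combination of functions $v(V)$. The functions $v(f)$, $|v(f)|$ and $v(Z)$ are elementary.

\begin{nasi}[Foliations]
A \emph{$p$-closed foliation} is a saturated subsheaf $\FF\subset T_X$ closed under brackets and $p$-th powers. Its field of first integrals $\KK'$ satisfies $\KK^p\subset\KK'\subset\KK$. For any such field, let $\pi:X\to X'$ be the finite homeomorphism with $\OO_{X'}=\OO_X\cap\KK'$. We fix non-zero top forms $\omega$ of $\KK$ and $\omega'$ of $\KK'$, and use them to define canonical divisors on all models.

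Put $\epsilon(E)=0$ if the prime divisor $E$ is invariant under the foliation, and $\epsilon(E)=1$ otherwise. On $X$, and likewise on every normal model, we have
\begin{equation}\label{cbf}
\pi^*K_{X'}=K_X+(p-1)K_\FF,\qquad \pi^*(\pi(E))=p^{\epsilon(E)}E
\end{equation}
(see \cite{Ekedahl, PW}). We use the first formula to fix $K_\FF$ as a $\Q$-divisor.
\end{nasi}

\begin{dfn}\label{uklt}
Let $t\in[0,1)$ be rational, and let $B\ge0$ be a $\Q$-divisor such that $K_t+B$ is $\Q$-Cartier. For a prime divisor $E$ on a normal model $g:Y\to X$, put
$$a(E):=1-t+t\epsilon(E)+\operatorname{coeff}_E\big(tK_{\FF_Y}+(1-t)K_Y-g^*(K_t+B)\big).$$
The quadruple $(X,\FF,B,t)$ is \emph{klt} if $a(E)>0$ for all $E$. It is \emph{uniformly klt} if, for every effective Cartier divisor $Z$, the quadruple $(X,\FF,B+cZ,t)$ is klt for some rational $c>0$.
\end{dfn}

For $t=0$, a klt pair with a log resolution is uniformly klt, by Izumi's inequality on the resolution. If $(X,B_0)$ is uniformly klt and $(\FF,B_1)$ is log canonical, then $(X,\FF,(1-t)B_0+tB_1,t)$ is uniformly klt, by linearity.

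By \eqref{cbf},
\begin{equation}\label{weights}
K_t=\lambda K_X+\mu\,\pi^*K_{X'},\qquad \lambda=1-\frac{pt}{p-1},\quad \mu=\frac t{p-1},
\end{equation}
and $1-t+t\epsilon(E)=\lambda+\mu p^{\epsilon(E)}$. We have $\lambda\ge0$ if and only if $t\le1-1/p$.

\begin{nasi}[The Cartier operator]
Define $\varphi:\KK\to\KK$ by $\varphi(f)\omega=\mathcal C(f\omega)$. This map is additive, and $\varphi(g^pf)=g\varphi(f)$. For every $\Z$-divisor $Z$ and $q=p^e$,
\begin{equation}\label{trace}
\varphi^e\big(H^0(K_X+qZ)\big)\subset H^0(K_X+Z).
\end{equation}
For a $p$-basis $x=(x_1,\dots,x_n)$ of $\KK$, define $\ell_x\in\KK^*$ by
$$\ell_x\,\omega=d\log x_1\wedge\dots\wedge d\log x_n .$$
For $\beta\in\Z^n$, the function $\varphi(x^\beta\ell_x)$ equals $x^{\beta/p}\ell_x$ if $p\mid\beta$, and is zero otherwise. In particular $\varphi(\ell_x)=\ell_x$. We define $\varphi'$ and $\ell'_{x'}$ for $\KK'$ in the same way.

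Let $v$ be divisorial. At the generic point of its divisor, choose local coordinates $z$ consisting of a uniformizer and $n-1$ units. Choose $z'$ similarly for $v|_{\KK'}$. If we extend $a$ homogeneously, then \eqref{weights} gives
\begin{equation}\label{logdisc}
a(v)=-\lambda v(\ell_z)-\mu v(\ell'_{z'})-v(K_t+B).
\end{equation}
\end{nasi}

We quote the following four results.

\begin{fact}\label{valfact}
Let $w$ be a non-trivial valuation of $\KK$ and $\Sigma\subset\KK^*$ a finite set. Then there are divisorial valuations arbitrarily close to $w$ on $\Sigma$ \textup{\cite[Section~2]{BJ}}. An extension of a divisorial valuation to a finite field extension is divisorial, and its restriction to a subfield containing $k$ is divisorial or trivial \textup{(}Abhyankar's inequality\textup{)}.
\end{fact}

\begin{fact}[{\cite[Theorem~7.3]{deJong}}]\label{dJ}
Let $Z$ be a proper closed subset of a projective variety $X$. Then there are an alteration $Y\to X$ with $Y$ smooth and projective, and a finite group $G$ acting on $Y$ over $X$, such that $k(Y)^G/k(X)$ is purely inseparable and the preimage of $Z$ lies in a simple normal crossing divisor.
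\end{fact}

\begin{fact}[{\cite[Theorem~0.2]{Keel}}]\label{keel}
Let $L$ be a nef line bundle on a projective $k$-scheme. Let $\mathbb E(L)$ be the union of the positive-dimensional subvarieties on which $L$ is not big. This set is closed, and we give it the reduced structure. Then $L$ is semi-ample if and only if $L|_{\mathbb E(L)}$ is.
\end{fact}

\begin{fact}[{\cite[Theorem~6]{Kollar}}]\label{kollar}
A finite set-theoretic equivalence relation on a scheme $S$ of finite type over $k$ has a geometric quotient in algebraic spaces. In particular the quotient map is finite.
\end{fact}

If $S$ is affine in Fact~\ref{kollar}, then the quotient is affine by Chevalley's theorem. So $\OO(S)$ is finite over the ring of functions which are constant on the equivalence classes.

\section{Logarithmic functions}

In this section we express the klt condition in the form used later.

\begin{dfn}\label{datum}
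A \emph{datum} consists of $X$, a field $\KK^p\subset\KK'\subset\KK$, a $\Q$-Cartier $\Q$-divisor $D$, and rational numbers $\lambda,\mu\ge0$ which are not both zero. Put $\Lambda:=\lambda K_X+\mu\pi^*K_{X'}$.

Let $r$ be a positive integer with $\lambda r,\mu r\in\Z$. A \emph{logarithmic function of degree $r$} is a product
$$g=s\,\ell_x^{\lambda r}\,(\ell'_{x'})^{\mu r},\qquad 0\ne s\in H^0(r(D-\Lambda)),$$
where $x$ and $x'$ are $p$-bases of $\KK$ and $\KK'$. For a valuation $v$ put
$$\alpha(v):=\sup_g\Big(-\frac{v(g)}r-v(D)\Big).$$
The datum is \emph{klt} if $\alpha(v)>0$ for every non-trivial $v$. We allow $\alpha(v)=\infty$. When the rest of the datum is fixed, we simply say that $D$ is klt.
\end{dfn}

Powers of logarithmic functions are logarithmic. So being klt is unaffected by $\Q$-linear equivalence of $D$, and by multiplying $(D,\lambda,\mu)$ by a positive rational number. Sections~3 and 4 prove the following theorem, from which our positive results follow.

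\begin{thm}\label{main}
For a klt datum with $D$ big, the ring $\bigoplus_{m\ge0}H^0(mD)$ is finitely generated.
\end{thm}

Call a point $\xi\in X$ \emph{ordinary} if $X$ is smooth at $\xi$, $X'$ is smooth at $\pi(\xi)$, and some section $s$ of some multiple $r(D-\Lambda)$ does not vanish at $\xi$.

\begin{lem}\label{ordinary}
Let $\xi$ be an ordinary point other than the generic point. Then there is a logarithmic function $g$, of some degree $r$, such that near $\xi$ the divisor $-(\dv g+rD)$ is an effective Cartier divisor passing through $\xi$.
\end{lem}

\begin{proof}
Take local coordinates $x$ at $\xi$ and $x'$ at $\pi(\xi)$ such that $x_1$ and $x_1'$ vanish there. With $s$ as above, we have
$$\dv g+rD=-\lambda r\dv(x_1\cdots x_n)-\mu r\dv(x'_1\cdots x'_n)$$
near $\xi$.
\end{proof}

\begin{lem}\label{compact}
Fix a klt datum. Let $\psi$ and $\psi_1$ be elementary functions, and assume $\psi(v)<\alpha(v)$ for all non-trivial $v$. Then there are $c>0$ and a space $\mathfrak l$, spanned by finitely many logarithmic functions of one degree $r$, such that
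$$\psi(v)+c\,\psi_1(v)\le -\frac{v(\mathfrak l)}r-v(D)\quad\text{for all }v.$$
In particular, every elementary function is bounded above by a constant multiple of $\alpha$.
\end{lem}

\begin{proof}
Fix a logarithmic function $g_0$. Choose a non-empty affine open set $U$ of ordinary points on which the following are units: $g_0$, and bases of the spaces defining $\psi$, $\psi_1$ and $v(D)$. If $v$ is centred on $U$, the inequality holds as soon as $\mathfrak l$ contains a power of $g_0$.

Let $z_1,\dots,z_N$ generate $\OO(U)$. Let $\mathcal V$ be the set of semivaluations $v:\OO(U)\to\R\cup\{\infty\}$ which are trivial on $k$ and satisfy $\min v(z_i)=-1$. It is compact for pointwise convergence. Every valuation not centred on $U$ has a positive multiple in $\mathcal V$. The functions $\psi$, $\psi_1$ and $v(D)$ extend continuously to $\mathcal V$, so they are bounded there.

We claim that each $w\in\mathcal V$ has a neighbourhood, a logarithmic function $g$ and a number $c_w>0$ such that
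$$-v(g)/r-v(D)\ge\psi(v)+c_w$$
for all valuations $v$ in the neighbourhood. If $w$ is a valuation, this follows from $\psi(w)<\alpha(w)$. If $w$ has kernel $\mathfrak p\ne0$, Lemma~\ref{ordinary} gives $g$ with $1/g=f_1/f_2$, where $f_1\in\mathfrak p$ and $f_2\notin\mathfrak p$. Then $-v(g)$ tends to $\infty$ as $v$ tends to $w$. This proves the claim.

Now take a finite subcover, and raise the resulting functions and $g_0$ to powers of a common degree. The last assertion is the case $\psi=0$.
\end{proof}

Next we compare Definitions~\ref{uklt} and \ref{datum}. The point is to pass from divisorial valuations to all valuations.

\begin{prop}\label{compare}
Let $(X,\FF,B,t)$ be uniformly klt with $t\le1-1/p$. Then $D=K_t+B$, with $\lambda$ and $\mu$ as in \eqref{weights}, gives a klt datum.
\end{prop}

\begin{proof}
Since $D-\Lambda=B\ge0$, we may take $s=1$ in Definition~\ref{datum}. Suppose that $w$ is non-trivial and $\alpha(w)\le0$. Fix a rational number $\varepsilon>0$.

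Choose a $p$-basis $x$ of $\KK$ with $\KK'=\KK^p(x_1,\dots,x_c)$. Then
$$x':=(x_1,\dots,x_c,x_{c+1}^p,\dots,x_n^p)$$
is a $p$-basis of $\KK'$. Put $\KK_i:=\KK^p(x_1,\dots,x_i)$.

\setcounter{step}{0}
\begin{step}
We show that $x$ can be chosen so that every term of an expansion $f=\sum_{0\le\beta_i<p}f_\beta^px^\beta$ has value at least $w(f)-\varepsilon$.

Replacing $x_i$ by $x_i-b$ with $b\in\KK_{i-1}$ changes neither $dx_1\wedge\dots\wedge dx_n$ nor $dx_1'\wedge\dots\wedge dx'_n$. As $\alpha(w)<\infty$, the number $\theta_i:=\sup_{b\in\KK_{i-1}}w(x_i-b)$ is therefore finite. We may assume $w(x_i)\ge\theta_i-\varepsilon/(np)$.

Let $\zeta$ be algebraic of degree less than $p$ over the completion of $\KK_{i-1}$. Since $x_i$ is purely inseparable over this field, all conjugates of $\zeta$ have the same distance from $x_i$. Their mean lies in the completion. Hence $w(x_i-\zeta)\le\theta_i$, and so
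$$w(x_i-\zeta)\le\min\{w(x_i),w(\zeta)\}+\varepsilon/(np).$$
Factoring a polynomial of degree less than $p$ into linear factors, we get
$$w\Big(\sum_{j<p}b_jx_i^j\Big)\le\min_j w(b_jx_i^j)+\varepsilon/n\qquad(b_j\in\KK_{i-1}).$$
Applying this for $i=n,\dots,1$ proves the claim.
\end{step}

\begin{step}
Let $\iota:\KK\to\KK[[s_1,\dots,s_n]]$ be the Taylor homomorphism with $\iota(x_i)=x_i(1+s_i)$, and write $\iota(f)=\sum_\gamma \partial_\gamma(f)s^\gamma$. We estimate its convergence.

By iterating Step~1, every term of $f=\sum_{0\le\beta_i<q}f_\beta^qx^\beta$ has value at least $w(f)-q\varepsilon$. If all $\gamma_i<q$, then $\partial_\gamma$ multiplies each of these terms by an integer. Taking $q$ minimal gives
$$w(\partial_\gamma f)\ge w(f)-p\varepsilon|\gamma|.$$
Let $\tilde w$ be the Gauss extension of $w$ with $\tilde w(s_i)=2p\varepsilon$. Then $\iota(f)$ converges for $\tilde w$, and $\tilde w(\iota(f))=w(f)$.
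\end{step}

\begin{step}
Let $\Sigma\subset\KK^*$ be a finite set on which $w$ is not identically zero. We construct a divisorial valuation $v$, as close as we like to $w$ on $\Sigma$, such that
\begin{equation}\label{derivbound}
v(\partial_\gamma f)\ge v(f)-2p\varepsilon|\gamma|\qquad\text{for all }f\text{ and }\gamma.
\end{equation}

Write $\KK=k(x)(y)$, and let $Q_0\in k[x,T]$ be the irreducible equation of $y$. It is separable in $T$. Write the elements of $\Sigma$ as ratios of non-zero elements $Q_j(x,y)$, $j\ge1$, with $Q_j\in k[x,T]$. Let $y_N\in\KK[s]$ be the truncation of $\iota(y)$ in degree $N$, and expand
$$Q_j(x(1+s),y_N+T)=\sum_iQ_{j,i}T^i,\qquad Q_{j,i}\in\KK[s].$$
As $N\to\infty$, Step~2 shows the following. The value $\tilde w(Q_{0,0})$ tends to $\infty$. The value $\tilde w(Q_{0,1})$ becomes constant and finite. For $j\ge1$, the value $\tilde w(Q_{j,0})$ becomes $w(Q_j(x,y))$. All the $\tilde w(Q_{j,i})$ stay bounded below.

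Fix a large $N$. By Fact~\ref{valfact}, choose a divisorial $w_1$ close to $w$ on the non-zero coefficients of the $Q_{j,i}$. Let $\tilde w_1$ be its Gauss extension with the same weights, which is divisorial on $\KK(s)$, and let $\mathbf M$ be the completion. By its Newton polygon, $\sum_i Q_{0,i}T^i$ has a root $T_0\in\mathbf M$ of large value. We obtain an embedding
$$\iota_1:\KK\to\mathbf M,\qquad x_i\mapsto x_i(1+s_i),\quad y\mapsto y_N+T_0.$$
Put $v:=\tilde w_1\circ\iota_1$. Then $v(Q_j(x,y))=\tilde w_1(Q_{j,0})$ for $j\ge1$, so $v$ is close to $w$ on $\Sigma$. The image of $\iota_1$ lies in a finite extension of $\KK(s)$, so $v$ is divisorial by Fact~\ref{valfact}.

The Hasse derivative $\partial_s^{[\gamma]}$ lowers $\tilde w_1$ by at most $2p\varepsilon|\gamma|$, and so it extends to $\mathbf M$. We have $\iota_1\circ\partial_\gamma=(1+s)^\gamma\partial_s^{[\gamma]}\circ\iota_1$ on $k(x)$, hence on the separable extension $\KK$. This gives \eqref{derivbound}.
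\end{step}

\begin{step}
We derive a contradiction.

Let $e_i$ be the $i$-th unit vector. The derivation $x_i\partial/\partial x_i$ is $\partial_{e_i}$. On $\KK'$, the derivation $x_i'\partial/\partial x_i'$ is $\partial_{e_i}$ for $i\le c$ and $\partial_{pe_i}$ for $i>c$. With $z$ as in \eqref{logdisc}, we have $\ell_z/\ell_x=\det(\partial_{e_i}z_j/z_j)$, and there is a similar formula for $z'$. So \eqref{derivbound} gives
$$a(v)\le-\lambda v(\ell_x)-\mu v(\ell'_{x'})-v(D)+2np(\lambda+p\mu)\varepsilon .$$
At $w$, the sum of the first three terms on the right is at most $\alpha(w)\le0$.

Fix $f$ with $w(f)>0$, independently of $\varepsilon$. By Step~3 we can arrange that
$$v(f)\ge w(f)/2\quad\text{and}\quad a(v)\le\varepsilon+2np(\lambda+p\mu)\varepsilon.$$
Write $f$ as a ratio of two sections of a line bundle, and let $Z$ be the divisor of the numerator. Since the quadruple is uniformly klt, $a(v)\ge c_0v(Z)\ge c_0v(f)$ for some $c_0>0$ independent of $\varepsilon$. For small $\varepsilon$ this is impossible.\qedhere
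\end{step}
\end{proof}

Finally we record three operations on klt data.

\begin{lem}\label{operations}
\begin{enumerate}
\item A klt datum remains klt over any algebraically closed extension of $k$.
\item Let $D$ be klt, $A$ semi-ample, and $Z$ effective and $\Q$-Cartier. Then $D+cZ+A$ is klt for all rational $c\ge0$ below a positive bound which does not depend on $A$.
\item Let $A$ be ample, and assume that $D_0-A,\dots,D_\rho-A$ are klt. For sufficiently divisible $d$, let $\xi$ be the tautological divisor on
$$\hat X:=\operatorname{Proj}_X\operatorname{Sym}\big(\textstyle\bigoplus_i\OO_X(dD_i)\big),$$
whose function field is $\KK(w_1,\dots,w_\rho)$. Then $\xi/d$ is klt for the subfield $\KK'(w_1,\dots,w_\rho)$ and the same $\lambda,\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For a valuation which is non-trivial on $\KK$, use a logarithmic function of the original datum. Any other non-trivial valuation is centred at an ordinary point, and Lemma~\ref{ordinary} applies.

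(2) Adding $A$ does not decrease $\alpha(v)$, since we may multiply by a section of $rA$ which does not vanish at the centre of $v$. Adding $cZ$ decreases $\alpha(v)$ by at most $cv(Z)$. Now use Lemma~\ref{compact}.

(3) Let $q:\hat X\to X$ be the projection, $T_0,\dots,T_\rho$ the coordinate hyperplanes, and $T=\sum T_i$. We may assume that each $dD_i$ is the pullback of a Cartier divisor on $X'$. Use the forms $\omega\wedge d\log w$ and $\omega'\wedge d\log w$. Then $\hat\Lambda=q^*\Lambda-(\lambda+\mu)T$, and the $p$-bases $(x,w)$ and $(x',w)$ give back the functions $\ell_x$ and $\ell'_{x'}$.

Let $v$ be a non-trivial valuation. Choose $i$ such that its centre is not in $T_i$, and represent $\xi/d$ by $\hat D=T_i/d+q^*D_i$. Choose a rational $c$ with $0<c<\lambda+\mu$ such that $cT+q^*A$ is ample. Let $g$ be a logarithmic function for $D_i-A$ of sufficiently divisible degree $r$. Let $s_1\in H^0(r(cT+q^*A))$ be a section which does not vanish at the centre of $v$. Then $gs_1$ is a logarithmic function for $\hat D$, and
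$$-v(gs_1)/r-v(\hat D)=-v(g)/r-v(q^*(D_i-A))+c\,v(T).$$
This is positive for a suitable $g$, unless $v|_\KK$ is trivial and $v(T)=0$. In that case the centre of $v$ is ordinary, and Lemma~\ref{ordinary} applies.
\end{proof}

\section{A substitute for the vanishing theorem}

In this section and the next we fix a klt datum with $D$ big. Finite generation of a section ring can be checked on a Veronese subring. So we scale the datum and assume that $\lambda,\mu\in\Z$ and that $D$ is $p$ times a Cartier divisor. Then $D=\pi^*D'$ for a Cartier divisor $D'$ on $X'$. Put
$$R_m:=H^0(mD),\qquad R:=\bigoplus_{m\ge0}R_mu^m\subset\KK[u],$$
$$h(v):=\inf_m\frac{v(R_m)}m=\lim_{m\to\infty}\frac{v(R_m)}m\ \ge\ -v(D).$$

Let $F\supset k$ be an algebraically closed field. We extend $\varphi$ to $(\KK\otimes_kF)[u]$ by
$$\varphi\big((f\otimes c)u^m\big)=(\varphi(f)\otimes c^{1/p})\,u^{m/p},$$
where the right side is zero if $p\nmid m$. This is the Cartier operator for the form $\omega\wedge d\log u$. We extend $\varphi'$ to $(\KK'\otimes_k F)[u]$ in the same way.

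\begin{dfn}\label{weight}
A \emph{weight} is a function $\nu:(\KK\otimes_kF)[u]\to\R\cup\{\infty\}$ which is infinite only at $0$, vanishes on $k^*$, and satisfies $\nu(fg)=\nu(f)+\nu(g)$. It has \emph{cost at most $C$} if there are real numbers $a,a'$ such that
$$\nu(\varphi(f))+a\ge\frac{\nu(f)+a}p,\qquad \nu(\varphi'(f'))+a'\ge\frac{\nu(f')+a'}p$$
for all $f$ and $f'$, and
$$\nu(su^r)\ge r(\lambda a+\mu a'-C)\quad\text{for all }r\ge1\text{ and }s\in H^0(r(D-\Lambda)).$$
The \emph{depth} $\delta(f)$ of $f\in R\otimes F$ is the supremum of the numbers $c$ such that $f$ is a finite sum of elements $f_i\in R\otimes F$ with $\nu(f_i)\ge c$.
\end{dfn}

Our weights will be sums of two valuations. Clearly
$$\delta\ge\nu,\qquad\delta(f+g)\ge\min\{\delta(f),\delta(g)\},\qquad\delta(fg)\ge\delta(f)+\delta(g).$$
A logarithmic function need not lie in $R$. Nevertheless, multiplication by it lowers the depth by a bounded amount.

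\begin{lem}\label{multiply}
Let $\nu$ have cost at most $C$, and let $g$ be a logarithmic function of degree $r$. Then there is an effective divisor $Z_g$ such that, for all $m$ and all $f\in\KK'\cap H^0(mD-Z_g)$, we have $fg\in R_{m+r}$ and
$$\delta(fg\,u^{m+r})\ge\delta(fu^m)-rC.$$
\end{lem}

\begin{proof}
Write $g=s\,\ell^{\lambda r}(\ell')^{\mu r}$. For a $\Z$-divisor $Z$ put
$$M(Z):=\bigoplus_{m\ge0}\big(H^0(mD+Z)\otimes F\big)u^m,$$
and define the depth $\delta_Z$ on $M(Z)$ using decompositions inside $M(Z)$.

Suppose that $0\ne y\in M(Z)$ and $y\ell\in M(Z+K_X)$. Let $y=\sum y_i$ with $y_i\in M(Z)$ and $\nu(y_i)\ge c$. For $q=p^e$,
$$y\ell=\varphi^e(y^{q-1}\cdot y\ell)=\sum\varphi^e(y_{i_1}\cdots y_{i_{q-1}}\cdot y\ell).$$
By \eqref{trace}, each summand lies in $M(Z+K_X)$. Its weight is at least
$$\frac{(q-1)c+\nu(y\ell)+a}q-a.$$
Letting $e\to\infty$, we get
\begin{equation}\label{step1}
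\delta_{Z+K_X}(y\ell)\ge\delta_Z(y)-a.
\end{equation}

Next suppose that $Z=\pi^*Z'$ for a $\Z$-divisor $Z'$, that $0\ne y\in M(Z)\cap\KK'[u]$, and that $y\ell'\in M(Z+\pi^*K_{X'})$. With $y_i$ as before, the $y_i^p$ have coefficients in $\KK'\otimes F$, and
$$y\ell'=\sum(\varphi')^e\big(y_{i_1}^p\cdots y^p_{i_{q/p-1}}\cdot y^p\ell'\big).$$
Using \eqref{trace} on $X'$, the same argument gives
\begin{equation}\label{step2}
\delta_{Z+\pi^*K_{X'}}(y\ell')\ge\delta_Z(y)-a'.
\end{equation}

Start from $y=fu^m$ and $Z=0$. Apply \eqref{step2} $\mu r$ times, and then \eqref{step1} $\lambda r$ times. If $Z_g$ is large enough, every partial product lies in the required module. We arrive in $M(r\Lambda)$, having lost at most $r(\lambda a+\mu a')$. Finally multiply by $su^r$, which maps $M(r\Lambda)$ into $R\otimes F$.
\end{proof}

The following theorem is the main result of this section. It says that if one linear system with mild singularities is deep, then the powers of every section have linearly growing depth, up to a fixed factor.

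\begin{thm}\label{key}
Let $\nu$ have cost at most $C$. Let $0\ne\mathfrak b\subset R_M$ be a subspace with $M\ge1$, let $N\in\Q_{>0}$, and let $\gamma>0$. Assume that
\begin{enumerate}
\item $v(\mathfrak b)<Mh(v)+N\alpha(v)$ for every non-trivial valuation $v$, and
\item $\delta(bu^M)\ge NC+\gamma$ for every $b\in\mathfrak b$.
\end{enumerate}
Then for every $m\ge1$ and $0\ne\sigma\in R_mu^m$ there are a non-zero homogeneous $\tau\in R$, a positive integer $i_0$ and a constant $c$ such that
$$\delta(\tau\sigma^i)\ge\frac{\gamma}{M+N}\,im-c$$
for all positive multiples $i$ of $i_0$.
\end{thm}

\begin{proof}
Write $\sigma=fu^m$. Since $v(f)\ge mh(v)$, the elementary function $\big(v(\mathfrak b)-\frac Mmv(f)\big)/N$ is less than $\alpha$ on non-trivial valuations. Lemma~\ref{compact} gives $\mathfrak l$ and $r$ with
$$v(\mathfrak b)+\frac Nrv(\mathfrak l)\le\frac Mmv(f)-Nv(D)\le\frac{M+N}mv(f)$$
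for all $v$. Choose $j\ge1$ such that $jN/r$ and $i_1:=j(M+N)/m$ are integers. Put $\mathfrak q:=\mathfrak b^j\mathfrak l^{jN/r}$ and $f_1:=f^{i_1}$.

Then $v(f_1)\ge v(\mathfrak q)$ for all $v$. By the valuative criterion for integral dependence, there is an equation
$$f_1^e+q_1f_1^{e-1}+\dots+q_e=0,\qquad q_i\in\mathfrak q^i.$$
So $V:=(\mathfrak q+kf_1)^{e-1}$ satisfies $f_1V\subset\mathfrak qV$.

Let $V^{[p]}$ be the space of $p$-th powers of elements of $V$, and let $Z$ be a large effective divisor. As $D$ is big, there is a non-zero $\tau_0\in\KK^p\cap H^0(m_0D-Z)$ for some $m_0$. For $i\ge0$ put
$$V_i:=\tau_0u^{m_0}\,V^{[p]}\,\sigma^{pi_1i}\subset R.$$
Every element of $V_{i+1}$ is a sum of products of
\begin{itemize}
\item an element of $V_i$,
\item $j$ factors $(bu^M)^p$ with $b\in\mathfrak b$, and
\item $jN/r$ factors $(gu^r)^p$, with $g$ among the finitely many logarithmic functions spanning $\mathfrak l$.
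\end{itemize}
All partial products have coefficients in $\KK^p$. The factors $\sigma$ and $bu^M$ only add zeros. So if $Z$ is large enough, independently of $i$, Lemma~\ref{multiply} applies to each multiplication by $(gu^r)^p$. Therefore
$$\inf_{V_{i+1}}\delta\ \ge\ \inf_{V_i}\delta+pj(NC+\gamma)-pjNC\ =\ \inf_{V_i}\delta+pj\gamma.$$
The depth is bounded below on the finite-dimensional space $V_0$. Take any non-zero $\tau\in V_0$, and put $i_0=pi_1$.
\end{proof}

The complete linear systems satisfy condition (1) with one fixed $N$.

\begin{lem}\label{approx}
There are positive integers $m_0$ and $N$ such that $R_m\ne0$ and $v(R_m)<mh(v)+N\alpha(v)$ for all $m\ge m_0$ and all non-trivial $v$.
\end{lem}

\begin{proof}
Fix a $p$-basis $x$, and choose $Z\ge0$ with $\ell_x\in H^0(K_X+Z)$ and $x_i^{-1}\in H^0(Z)$ for all $i$. Choose $m_1\ge1$ and $0\ne\tau\in H^0(m_1D-K_X-(n+1)Z)$.

Let $m\ge1$ and $q=p^e$. Expand $0\ne f\in R_{qm}$ as $\sum_{0\le\beta_i<q}f_\beta^qx^\beta$. By \eqref{trace},
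$$f_\beta\ell_x=\varphi^e(fx^{-\beta}\ell_x)\in H^0(K_X+mD+(n+1)Z),$$
so $\tau\ell_xf_\beta\in R_{m+m_1}$. For some $\beta$ we have $v(f_\beta)\le v(f)/q+\sum_i|v(x_i)|$. Letting $e\to\infty$ and using $h(v)\ge-v(D)$, we obtain
$$v(R_{m+m_1})\le(m+m_1)h(v)+m_1v(D)+v(\tau\ell_x)+\sum_i|v(x_i)|.$$
By Lemma~\ref{compact}, the last three terms are bounded by a multiple of $\alpha(v)$.
\end{proof}

\section{X-method in arbitrary dimension}

In this section we prove Theorem~\ref{main}. By Lemma~\ref{operations}(1), we may assume that $k$ is uncountable.

We begin by showing that $h$ takes its values in a finite list of explicit functions.

\begin{prop}\label{newton}
There are $f_1,\dots,f_s\in\KK^*$ and a positive integer $d$ such that, for every valuation $v$, we have $h(v)=v(f_j)/d$ for some $j$.
\end{prop}

\begin{proof}
Take $m_0$ and $N$ from Lemma~\ref{approx}. Put $C:=(\lambda+\mu)p(n+1)$ and $\kappa:=NC+1$. Let $\mathfrak n_0$ be the kernel of
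$$(\KK\otimes_k\KK)[u]\to\KK,\qquad f\otimes g\mapsto fg,\quad u\mapsto1.$$
The space of jets $J:=(\KK\otimes_k\KK)[u]/\mathfrak n_0^\kappa$ has finite dimension $d_0$ over the second factor $\KK$.

Choose a basis of $R_mu^m$ for each $m$ with $m_0\le m\le m_0+d_0$. List all these elements as $b_1,b_2,\dots$, and let $m_i$ be the degree of $b_i$. Call a set $I$ of indices a \emph{base} if the images of the $b_i\otimes1$, $i\in I$, form a basis of the span of all the images in $J$. Let $\Delta_I\in\KK^*$ be the determinant of this basis with respect to a fixed one, and put $m_I:=\sum_{i\in I}m_i$.

It suffices to prove that, for each $v$, the minimum of
$$v(\Delta_I)-m_Ih(v)$$
is attained by two bases with different values of $m_I$. Suppose that this fails for some $v$.

\setcounter{step}{0}
\begin{step}
We define a weight.

Extend $v$ to an algebraically closed field $F\supset\KK$ containing an element $\zeta$ with $v(\zeta)=-h(v)$. Let
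$$\operatorname{ev}:(\KK\otimes_kF)[u]\to F,\qquad f\otimes c\mapsto fc,\quad u\mapsto\zeta,$$
and let $\nu_1$ be the order of vanishing at the smooth point $\mathfrak n=\ker(\operatorname{ev})$. Let $\nu_2$ be the Gauss valuation: $\nu_2(\sum y_i\otimes c_i)=\min v(c_i)$ whenever the $y_i\in\KK[u]$ are linearly independent over $k$. Put $\nu:=\nu_1+\theta\nu_2$, where $\theta>0$ is chosen below.

The form $\omega\wedge d\log u$ has no zero or pole at $\mathfrak n$. By the formula for $\mathcal C$ on monomials, $\nu_1$ satisfies the first inequality of Definition~\ref{weight} with $a=n+1$. On $(\KK'\otimes F)[u]$, the valuation $\nu_1$ is monomial with weights $1$ and $p$, as one sees from the $p$-bases $x,x'$ in the proof of Proposition~\ref{compare}. So it satisfies the second inequality with $a'=p(n+1)$. The valuation $\nu_2$ satisfies both with $a=a'=0$. Both valuations vanish on $su^r$ for $s\in\KK^*$. Hence $\nu$ has cost at most $C$, for every $\theta$.
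\end{step}

\begin{step}
We find a deep linear system.

Let $I$ be a minimizing base. Since $|I|\le d_0$, some degree $M\in[m_0,m_0+d_0]$ does not occur in $I$. Let $b_j$ have degree $M$. The substitution $u\mapsto\zeta u$ identifies the jets at $\mathfrak n$ with $J\otimes_\KK F$, and it multiplies $b_i$ by $\zeta^{m_i}$. By Cramer's rule,
$$b_j-\sum_{i\in I}c_ib_i\in\mathfrak n^\kappa,$$
where each $c_i$ is either zero or of the form $\pm\Delta_{I'}\zeta^{m_{I'}}/(\Delta_I\zeta^{m_I})$ for the base $I'=(I\setminus\{i\})\cup\{j\}$. As $m_{I'}\ne m_I$, our assumption gives $v(c_i)>0$.

Choose $\theta$ with $\theta v(c_i)\ge\kappa$ for all these finitely many coefficients. In the decomposition $b_j=(b_j-\sum c_ib_i)+\sum c_ib_i$, every summand then has weight at least $\kappa$. Hence $\delta\ge NC+1$ on $R_Mu^M$.
\end{step}

\begin{step}
We apply Theorem~\ref{key} with $\mathfrak b=R_M$ and $\gamma=1$.

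By the definition of $h$, we have $v(\operatorname{ev}(y))\ge\nu_2(y)$ for $y\in R\otimes F$. Moreover $\operatorname{ev}(y)=0$ unless $\nu_1(y)=0$. It follows that $v(\operatorname{ev}(y))\ge\delta(y)/\theta$.

Apply this to $y=\tau\sigma^i$, where $\sigma=fu^m$ and $0\ne f\in R_m$, and let $i\to\infty$. We obtain
$$\frac{v(f)}m-h(v)\ge\frac1{\theta(M+N)}.$$
The right side does not depend on $f$ or $m$. This contradicts the definition of $h$.\qedhere
\end{step}
\end{proof}

\begin{dfn}\label{nefmodel}
A \emph{nef model} of $R$ is a triple $(Y,G,P)$ with the following properties. The variety $Y$ is smooth and projective, and $k(Y)$ is finite over $\KK$. The finite group $G$ acts on $Y$ fixing $\KK$, and $k(Y)^G/\KK$ is purely inseparable. Finally, $P$ is a $G$-invariant $\Q$-divisor such that
\begin{enumerate}
\item $R_m=\KK\cap H^0(Y,mP)$ for all $m$, and
\item for every closed point $y\in Y$, the infimum of $\frac1m\mult_y(\dv f+mP)$ over $m\ge1$ and $0\ne f\in R_m$ is zero.
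\end{enumerate}
\end{dfn}

\begin{prop}[Zariski decomposition]\label{zariski}
The ring $R$ has a nef model.
\end{prop}

\begin{proof}
Take the $f_j$ of Proposition~\ref{newton}. Apply Fact~\ref{dJ} to a blow-up of $X$ on which all the $f_j/f_{j'}$ define morphisms to $\mathbb P^1$. We obtain $g:Y\to X$ and $G$ such that $g^*D$ and all the $\dv f_j$ are supported in one simple normal crossing divisor. Put
$$P:=-\sum_{E\subset Y}h(\ord_E|_\KK)\,E.$$
By Proposition~\ref{newton}, this is a $G$-invariant $\Q$-divisor with support in the same divisor. We have $R_m\subset H^0(Y,mP)$ and $P\le g^*D$, which gives (1).

Let $y$ be a closed point, and choose local coordinates adapted to the normal crossing divisor. For $b\in\R_{\ge0}^n$, let $v_b$ be the monomial valuation with weights $b$. The function $H(b):=h(v_b)$ is an infimum of continuous, concave, homogeneous functions. So it is concave and upper semicontinuous, and it is continuous on the open orthant.

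The functions $v_b(f_j)/d$ are linear in $b$. Either $f_j/f_{j'}$ or its inverse is regular at $y$, so on the open orthant any two of these functions are equal everywhere or nowhere. By connectedness, $H$ agrees on the open orthant with one linear function $H_1$.

Upper semicontinuity gives $H(e_i)\ge H_1(e_i)$. For interior $b$, the inequality $H(b+e_i)\ge H(b)+H(e_i)$ gives the converse. Thus $H(1,\dots,1)=\sum_iH(e_i)=-\mult_yP$, which is (2).
\end{proof}

The next two lemmas concern an arbitrary smooth projective variety $Y$ of dimension $n$. Fix a very ample divisor $H$ such that $T_Y(H)$ is globally generated.

\begin{lem}\label{derivative}
\begin{enumerate}
\item Let $\Delta$ be an effective Cartier divisor. Let $\mathfrak a$ be the ideal generated by the Hasse derivatives of order at most $i$ of its local equations. Then $\mathfrak a\otimes\OO_Y(\Delta+iH)$ is a quotient of a nef vector bundle.
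\item Let $\Delta$ be an effective $\Q$-divisor, let $y$ and $z$ be closed points on an integral curve $\Gamma$, and put $c=\mult_z\Delta$. Then
$$(\Delta+cH)\cdot\Gamma\ge(\mult_y\Delta-c)\,\mult_y\Gamma.$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) The sheaf of differential operators of order at most $i$ on $\OO_Y(\Delta)$ surjects onto $\mathfrak a\otimes\OO_Y(\Delta)$. It is filtered by the divided powers of $T_Y$ of degree at most $i$. These become globally generated after twisting by $iH$.

(2) We may assume that $\Delta$ is Cartier. Take $i=c$ in (1). Then $\mathfrak a$ is the unit ideal at $z$ and has order at least $\mult_y\Delta-c$ at $y$. Pull back to the normalization of $\Gamma$ and take the degree of the resulting quotient line bundle.
\end{proof}

By (2), the divisor $P$ of a nef model is nef. It is big because $D$ is big. We call a curve \emph{$P$-trivial} if its intersection number with $P$ is zero.

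\begin{lem}\label{localize}
Let $P$ be a nef and big $\Q$-divisor, $y$ a closed point, and $\kappa$ a positive integer. Then there is a connected closed set $Z\ni y$, all of whose curves are $P$-trivial, with the following property. For all large $l$ and all sufficiently divisible $j$, the sections of $j(lP+3H)$ with multiplicity at least $\kappa j$ at $y$ have no base point outside $Z$.
\end{lem}

\begin{proof}
Consider all effective $\Q$-divisors $\Delta$ such that $\mult_y\Delta\ge\kappa+1$ and $\Delta\sim_\Q lP+H$ for some $l\ge0$. Let $Z_0$ be the closed set of points at which all of them have multiplicity at least $1$.

\setcounter{step}{0}
\begin{step}
We show that $Z_0$ contains no integral curve $\Gamma$ with $P\cdot\Gamma>0$.

Choose $d\ge1$ such that $I_\Gamma(dH)$ is globally generated. Take $N>(2d(\kappa+1))^n$ distinct smooth points $z_i$ of $\Gamma$, and let $E_i$ be the exceptional divisors of their blow-up. Every integral curve $\Gamma'\ne\Gamma$ satisfies $dH\cdot\Gamma'\ge\sum_i\mult_{z_i}\Gamma'$. So $lP+H-\frac1d\sum E_i$ is nef for large $l$, and $lP+H-\frac1{2d}\sum E_i$ is ample.

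By Serre vanishing, for large and divisible $j$ the sections of $j(lP+H)$ surject onto $\bigoplus_i\OO_Y/\mathfrak m_{z_i}^{j/2d}$. This space has larger dimension than $\OO_Y/\mathfrak m_y^{(\kappa+1)j}$. So some section has multiplicity at least $(\kappa+1)j$ at $y$ and less than $j$ at some $z_i$. Thus $z_i\notin Z_0$.
\end{step}

\begin{step}
Let $Z$ be the connected component of $Z_0$ through $y$. We remove the other components.

Finitely many divisors $\Delta_1,\dots,\Delta_s$ suffice to define $Z_0$. Let $l$ be large, and choose $j$ such that $jP$ and all the $j\Delta_i$ are Cartier. Let $\mathfrak a$ be generated by the derivatives of order less than $j$ of the local equations of all the $j\Delta_i$. Its zero set is $Z_0$, and its order at $y$ is at least $\kappa j$.

Put $L:=j(lP+2H)$. On the blow-up of $\mathfrak a$, write the exceptional Cartier divisor as $E+E'$, where $E$ lies over $Z$ and $E'$ over $Z_0\setminus Z$. By Lemma~\ref{derivative}(1), $L-E-E'$ is nef. Then $L-E$ is nef. Indeed, a curve inside $E'$ is disjoint from $E$, and any other curve has non-negative intersection with $E'$.

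Let $\mathfrak a_1$ be the ideal which equals $\mathfrak a$ near $Z$ and is trivial elsewhere. It follows that $L+jH-E$ is ample on the blow-up of $\mathfrak a_1$. Its large multiples give the required sections.\qedhere
\end{step}
\end{proof}

We come to the second application of Theorem~\ref{key}. Let $(Y,G,P)$ be a nef model. For closed points, write $y\approx z$ if some point of the orbit $Gy$ is joined to $z$ by a possibly empty chain of $P$-trivial curves. This is an equivalence relation.

\begin{prop}\label{separate}
\begin{enumerate}
\item The relation $\approx$ is closed in $Y\times Y$.
\item Let $T\subset Y$ be a positive-dimensional subvariety on which $P$ is not big. Then every closed point $y\in T$ lies on a curve in $T$ which is contained in the class of $y$.
\end{enumerate}
\end{prop}

\begin{proof}
We take $F=k$. For a closed point $y$, define a valuation of $\KK[u]$ by
$$\nu_y\Big(\sum f_mu^m\Big):=\min_m\mult_y(\dv f_m+mP).$$
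It is non-negative on $R$.

\setcounter{step}{0}
\begin{step}
We show that the weights $\nu_y+\nu_z$ have cost at most a constant $C>0$ which is independent of $y$ and $z$.

The map $f\mapsto\varphi(f)^p$ is $\KK^p$-linear. Let $\KK_s$ be the separable closure of $\KK$ in $k(Y)$. The map extends $\KK_s^p$-linearly, first to $\KK_s=\KK\otimes_{\KK^p}\KK_s^p$ and then to $k(Y)$. The extension $\Phi$ is linear over $k(Y)^q$ for some power $q$ of $p$.

On each member of a finite affine cover of $Y$, there is a regular function $e\ne0$ with $e\Phi(\OO_Y)\subset\OO_Y$. By linearity over $q$-th powers,
$$\mult_y(e\Phi(f))\ge\mult_y f-nq$$
for all $f\in k(Y)^*$. Hence $p\mult_y\varphi(f)-\mult_yf$ is bounded below, uniformly in $y$ and $f\in\KK^*$. This gives a uniform $a$ in Definition~\ref{weight}, and the same argument gives a uniform $a'$.

Finally, choose a very ample divisor $H_X\ge D-\Lambda$ on $X$. Every $s\in H^0(r(D-\Lambda))$ satisfies $v(s)\ge r\,v(H^0(H_X))$ for all $v$. So $\nu_y(su^r)/r$ is bounded below uniformly.
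\end{step}

\begin{step}
We describe countably many constructible sets which cover the pairs $y\not\approx z$.

Choose a positive integer $l_0$ and an effective $\Q$-divisor $\Theta\sim_\Q l_0P-3H$. A bar over a divisor will denote its average over $G$. The value of an element of $k(Y)^*$ is bounded in terms of the values of the coefficients of its minimal polynomial over $\KK$. So Lemma~\ref{compact} gives a positive integer $N_0$ with $v(\overline\Theta)<N_0\,\alpha(v|_\KK)$ for all non-trivial valuations $v$ of $k(Y)$. Fix an integer $\kappa\ge N_0C+1$.

For positive integers $j,l$ with $jP$ Cartier, let $\Bs_{j,l}(y)$ be the base locus of the sections of $j(lP+3H)$ with multiplicity at least $|G|\kappa j$ at $y$. The set
$$S_{j,l}:=\{(y,z)\mid G\cdot\Bs_{j,l}(y)\cap G\cdot\Bs_{j,l}(z)=\emptyset\}$$
is constructible. Any two points of a connected projective set are joined by a chain of curves. So, by Lemma~\ref{localize}, every pair with $y\not\approx z$ lies in some $S_{j,l}$.
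\end{step}

\begin{step}
Let $(y,z)\in S_{j,l}$ and put $\varepsilon_l:=1/(4(l+l_0+N_0))$. We show that there are $G$-invariant effective $\Q$-divisors $\Delta\sim_\Q P$ with $\mult_y\Delta\ge\varepsilon_l$ and with $\mult_z\Delta$ arbitrarily small.

Every $G$-orbit avoids one of the two base loci. Hence there are finitely many effective $\Delta_i\sim_\Q lP+3H$ such that the $\overline\Delta_i$ have no common point, and each $\overline\Delta_i$ has multiplicity at least $\kappa$ at $y$ or at $z$. Take norms under $G$ and then $p$-th powers, and use Definition~\ref{nefmodel}(1). For some positive integer $e$ and $M=e(l+l_0)$, we get $b_i\in R_M$ with
$$\dv b_i+MP=e(\overline\Delta_i+\overline\Theta).$$
Let $\mathfrak b$ be their span. Let $v$ be a non-trivial valuation of $\KK$, extended to $k(Y)$. Since $h(v)\ge-v(P)$,
$$v(\mathfrak b)=-Mv(P)+e\,v(\overline\Theta)<Mh(v)+eN_0\,\alpha(v).$$
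For the weight $\nu_y+\nu_z$, the depth on $\mathfrak bu^M$ is at least $e\kappa\ge eN_0C+e$. So Theorem~\ref{key} applies with $N=eN_0$ and $\gamma=e$, and $\gamma/(M+N)=4\varepsilon_l$.

By Definition~\ref{nefmodel}(2), choose $\sigma\in R_mu^m$ with $\nu_z(\sigma)/m$ as small as we like, and in particular less than $\varepsilon_l$. For large $i$ divisible by $i_0$, the element $\tau\sigma^i$ is a sum of elements of $R$ of weight at least $3\varepsilon_lim$. Taking homogeneous components and grouping the terms, we get
$$\tau\sigma^i=f'+f'',\qquad\nu_y(f')\ge\tfrac32\varepsilon_lim,\quad\nu_z(f'')\ge\tfrac32\varepsilon_lim,$$
with $f',f''\in R$ of the same degree as $\tau\sigma^i$. For large $i$ we have $\nu_z(\tau\sigma^i)<\nu_z(f'')$. Hence $f'\ne0$ and $\nu_z(f')=\nu_z(\tau\sigma^i)$. The divisor of the section $f'$ on $Y$, divided by its degree, is the required $\Delta$.
\end{step}

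\begin{step}
We prove (1) and (2).

Let $\Gamma$ be a $P$-trivial integral curve through $y$ and $z$, and let $\Delta\sim_\Q P$ be effective. By Lemma~\ref{derivative}(2),
$$\mult_z\Delta\ge\frac{\mult_y\Delta}{1+H\cdot\Gamma}.$$
Applying this along a chain, Step~3 shows that $y\not\approx z$ for all $(y,z)\in S_{j,l}$.

On the other hand, $\approx$ is a countable union of closed sets, one for each bound on the degree of the chain, because Chow varieties are proper. These closed sets and the $S_{j,l}$ cover the closed points of $Y\times Y$. Over an uncountable field, a countable cover by constructible sets has a finite subcover. This proves (1). It also shows that Step~3 holds for all pairs $y\not\approx z$ with one constant $\varepsilon>0$ in place of $\varepsilon_l$.

Let $\Gamma$ be an integral curve through $y$ which is not contained in the class of $y$. By Step~3 and Lemma~\ref{derivative}(2), we have $P\cdot\Gamma\ge\varepsilon\mult_y\Gamma$. If (2) failed at $y$, the Seshadri constant of $P|_T$ at $y$ would therefore be at least $\varepsilon$. This would give $P^{\dim T}\cdot T\ge\varepsilon^{\dim T}>0$, a contradiction.\qedhere
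\end{step}
\end{proof}

We now construct sections. To control the line bundle along the $P$-trivial curves, we apply Proposition~\ref{separate} on a $\mathbb P^1$-bundle.

\begin{thm}\label{semiample}
If $(Y,G,P)$ is a nef model of $R$, then $P$ is semi-ample.
\end{thm}

\begin{proof}
\setcounter{step}{0}
\begin{step}
We construct an equivalence relation on a $\mathbb G_m$-torsor over $Y$.

Write $D\sim_\Q A+Z$ with $A$ ample and $Z\ge0$. For small rational $c>0$, the divisors $(1+c)D-cA$ and $(1+2c)D-cA$ are klt by Lemma~\ref{operations}(2). By Lemma~\ref{operations}(3), there are integers $0<a<b$ such that $aP$ and $bP$ are Cartier and
$$\hat R_j:=\bigoplus_{i=0}^jR_{(j-i)a+ib}\,w^i\subset\KK(w)$$
are the graded pieces of the section ring of a big klt datum.

Let $q:W\to Y$ be the $\mathbb P^1$-bundle of $\OO_Y(aP)\oplus\OO_Y(bP)$, and put $L:=(b-a)P$. It has two disjoint sections $T_0,T_1$ with $\dv w=T_1-T_0+q^*L$. Let $G$ act on $W$ fixing $w$, and put $\hat P:=T_0+aq^*P$. Then $(W,G,\hat P)$ is a nef model of $\hat R$. Condition (1) of Definition~\ref{nefmodel} holds term by term, and condition (2) follows by using the summands $i=0$ and $i=j$. So Proposition~\ref{separate} applies to $W$.

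The divisor $T_0\sim T_1+q^*L$ is nef. Hence a $\hat P$-trivial curve has degree zero on $T_0$, $q^*L$ and $T_1$. Such an integral curve either lies in $T_0\cup T_1$ or is disjoint from it. Conversely, every complete curve in the $\mathbb G_m$-torsor
$$Y^\circ:=W\setminus(T_0\cup T_1)=\Spec_Y\bigoplus_{m\in\Z}\OO_Y(mL)$$
is $\hat P$-trivial. Thus $\approx$ restricts to a closed $\mathbb G_m$-invariant equivalence relation on $Y^\circ$ whose two projections are proper. Every connected complete subset of $Y^\circ$ lies in one class.

For a reduced closed subscheme $T\subset Y$, let $T^\circ$ be its preimage in $Y^\circ$. Sections of $mL|_T$ are the functions of degree $m$ on $T^\circ$. We prove the following statement by induction on $\dim T$, the empty case being trivial.

\smallskip
\noindent$(*)$ \emph{The homogeneous functions of positive degree on $T^\circ$ which take equal values at equivalent points have no common zero.}
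\smallskip

The theorem follows from the case $T=Y$.
\end{step}

\begin{step}
We show that $L|_T$ is semi-ample.

Let $T':=\mathbb E(L|_T)$, and let $T''$ be a general hyperplane section of $T'$ with its reduced structure. Every point of $T'$ lies on a positive-dimensional subvariety $S\subset T'$ on which $P$ is not big. Then $\hat P$ is not big on $q^{-1}S$. By Proposition~\ref{separate}(2), each point of $T'^\circ$ lies on a complete curve in $T'^\circ$ contained in its class. The image of this curve in $Y$ is a curve, so it meets $T''$. Hence
$$Q:=\{(y,z)\in T'^\circ\times T''^\circ\mid y\approx z\}$$
is proper and surjective over $T'^\circ$.

Let $f$ be one of the functions on $T''^\circ$ given by $(*)$. The image of
$$Q\to T'^\circ\times\mathbb A^1,\qquad(y,z)\mapsto(y,f(z)),$$
is proper and bijective over $T'^\circ$. So its projection to $T'^\circ$ is a finite universal homeomorphism. Therefore $y\mapsto f(z)^{p^e}$ is a regular homogeneous function on $T'^\circ$ for some $e$. These functions have no common zero. Thus $L|_{T'}$ is semi-ample, and so is $L|_T$ by Fact~\ref{keel}.
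\end{step}

\begin{step}
We prove $(*)$ for $T$.

By Step~2, the cone $S:=\Spec\bigoplus_{m\ge0}H^0(T,mL)$ is of finite type. Let $S_0$ be its finite set of vertices. The morphism $T^\circ\to S\setminus S_0$ is proper and surjective with connected fibres. So $\approx$ descends to a closed equivalence relation on $S\setminus S_0$ with proper projections.

Add $S_0\times S_0$ to this relation. The result is a closed $\mathbb G_m$-invariant equivalence relation on $S$. Its projections have finite fibres over $S_0$, so they are finite by the graded Nakayama lemma. By Fact~\ref{kollar}, $\OO(S)$ is finite over the graded subring of invariant functions. Hence the invariants of positive degree have no common zero outside $S_0$. This is $(*)$.\qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take a nef model by Proposition~\ref{zariski}. By Theorem~\ref{semiample}, the ring $\bigoplus_mH^0(Y,mP)$ is finitely generated. It is integral over its $G$-invariants. Each invariant has a $p^e$-th power in $R$, by Definition~\ref{nefmodel}(1). So this ring is finite over $R$, and $R$ is finitely generated by the Artin--Tate lemma.
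\end{proof}

\section{Applications to the minimal model theory}

In this section we prove the positive results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{0fg}]
Part (1) follows from Proposition~\ref{compare} and Theorem~\ref{main}.

For (2), add to the list one more divisor $K_t+B_0+A'$, with $A'$ so ample that this sum is ample. The original ring is a quotient of the new one, so we may assume that some $D_i$ is ample. Choose an ample $\Q$-divisor $A$ such that all the $A_i-A$ are ample. By Proposition~\ref{compare} and Lemma~\ref{operations}(2), each $D_i-A$ is klt. The divisor $\xi$ of Lemma~\ref{operations}(3) is big. By Theorem~\ref{main}, its section ring
$$\bigoplus_{m_0,\dots,m_\rho\ge0}H^0\Big(\sum m_idD_i\Big)$$
is finitely generated. The ring in the statement is integral over this one, and the extension of fraction fields is finite. So it is finitely generated too.
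\end{proof}

\begin{proof}[Proof of Theorem~\ref{0bpf}]
By Kodaira's lemma and the uniform klt condition, we may enlarge $B$ slightly and assume that $L-(K_t+B)$ is ample. Let $H$ be ample. By Theorem~\ref{0fg}(2), the bigraded ring of $L$ and $L+H$ has finitely many homogeneous generators. After passing to a Veronese subring, we may assume that both divisors are Cartier.

Fix a closed point $x$. The bidegrees of the generators which do not vanish at $x$ span a closed cone. This cone contains the open quadrant, since the divisors there are ample. So some generator which does not vanish at $x$ has bidegree $(m,0)$ with $m>0$. Hence $L$ is semi-ample.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{0flip}]
Choose a very ample divisor $H$ on $Z$ such that $f^*H-(K_t+B)$ is ample. Since $f^*H$ is nef and big, Theorem~\ref{0fg}(2) applies to $D_0=f^*H$ and $D_1=K_t+B+f^*H$. In their bigraded ring, invert a non-zero section $s$ of $H$ and take the part whose first degree is zero. The result is finitely generated, and it is the required algebra over the affine open set $\{s\ne0\}$.
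\end{proof}

\section{Examples in dimension two}

For $t>1-1/p$ the coefficient $\lambda$ in \eqref{weights} is negative, and Lemma~\ref{multiply} is no longer available. The following example shows that the conclusions themselves fail. It proves Theorem~\ref{0sharp}.

\begin{ex}
Let $k\ne\overline{\mathbb F}_p$, and let $t$ be rational with $1-1/p<t<1$. There is a rational surface $X$ with only $A_{p-1}$ singularities, a uniformly klt quadruple $(X,\FF,B,t)$, and a nef and big Cartier divisor $L$ with the following properties. The divisor $L-(K_t+B)$ is ample, $L$ is not semi-ample, and the section ring of $L$ is not finitely generated.
\end{ex}

\begin{proof}[Construction]
Fix $\tau\in k^*$ which is not a root of unity. On $\mathbb P^1\times\mathbb P^1$, with coordinates $x,y$, consider the foliation generated by $\partial/\partial x$ and the invariant curves
$$\{y=x^p\},\qquad\{y=\tau x^p\}.$$
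Each curve has self-intersection $2p$. They meet only at $(0,0)$ and $(\infty,\infty)$, with multiplicity $p$ at each point.

Choose five other points on each curve, with ten distinct $x$-coordinates. Include the points $x=1$ and $x=\tau$ of the first curve. At each chosen point blow up the ideal $((x-c)^p,z)$, where $c$ is its $x$-coordinate and $z$ is a local equation of the curve. Let $X$ be the resulting surface, $\FF$ the induced foliation, and $E_c$ the exceptional curves. Let $C_1,C_2$ be the strict transforms, and put $C=C_1+C_2$.

Each $E_c$ carries one singular point, with equation $(x-c)^p=zw$. It meets $C$ transversally at one smooth point of $X$. The divisor $K_\FF$ is the pullback of the canonical class of the $x$-line. We have
$$C_i^2=-3p,\qquad C_1\cdot C_2=2p,\qquad K_\FF\cdot C_i=(K_X+C_i)\cdot C_i=-2.$$
Put $B:=(1-\eta)(1-t)C$ for a small rational $\eta>0$. Since $p(1-t)<1$,
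\begin{equation}\label{negative}
(K_t+B)\cdot C_i=-2+(2+\eta)p(1-t)<0.
\end{equation}

\setcounter{step}{0}
\begin{step}
We show that $(X,\FF,B,t)$ is uniformly klt.

Let $v=\ord_E$, with ordinary log discrepancy $A_X(v)$. Near the centre of $v$, the foliation has a generator $\partial$ with $\partial\xi=1$, where $\xi$ is $x$ or $1/x$ and is regular there. Write $\partial=g\partial_E$, where $\partial_E$ generates the foliation at the generic point of $E$. Since $v(\partial_E\xi)\ge v(\xi)-\epsilon(E)$, we get $\epsilon(E)-v(g)\ge v(\xi)$. So, for any boundary $B'$,
$$a(E)\ge(1-t)A_X(v)+t\,v(\xi)-v(B').$$
Since $X$ has Du Val singularities, $(X,\FF,0,t)$ is uniformly klt. By linearity, it remains to prove $a(E)\ge0$ for $B'=(1-t)C$.

This is clear away from $C_1\cap C_2$, where $(X,C)$ is log canonical. At a point of $C_1\cap C_2$, the equations of the two curves differ by a non-zero constant times $\xi^p$. So we may assume $v(C_2)\le p\,v(\xi)$. Also $A_X(v)\ge v(C_1)+v(\xi)$. Therefore
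$$a(E)\ge\big(1-p(1-t)\big)v(\xi)\ge0.$$
\end{step}

\begin{step}
We construct $L$.

The intersection matrix of $C_1,C_2$ is negative definite. So for each ample divisor $H$ there are positive rational numbers $a_1,a_2$ such that $L_H:=H+a_1C_1+a_2C_2$ has degree zero on $C_1$ and $C_2$. This divisor is nef and big, and it is positive on all other curves.

Let $N$ be the Cartier divisor $p(E_1-E_\tau)$. It has degree zero on both $C_i$. The seminormalization of $C$ is a cycle of two projective lines glued at $x=0$ and $x=\infty$. On this cycle, $N$ has class $\tau^{\pm p}\in\operatorname{Pic}^0=k^*$, which is not torsion.

Choose $H$ such that $H+N$ is also ample. Then $L_{H+N}-L_H=N$. Replacing $H$ by $H+N$ if necessary, we may assume that $L_H|_C$ is not torsion. As $L_H|_C$ is numerically trivial, $L_H$ is not semi-ample.

Let $L:=mL_H$, where $m$ is so large and divisible that $L$ is Cartier and $mH-(K_t+B)$ is ample. Then $L-(K_t+B)$ is the sum of an ample divisor and an effective divisor supported on $C$. It is positive on the $C_i$ by \eqref{negative}. So it is ample by the Nakai criterion.

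Finally, $L-c(a_1C_1+a_2C_2)$ is ample for all small $c>0$. Hence the asymptotic order of vanishing of $L$ along every divisorial valuation is zero. If the section ring were finitely generated, the base ideal of one multiple of $L$ would compute all these orders, and that multiple would be free. This is a contradiction.\qedhere
\end{step}
\end{proof}

\end{document}
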